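\documentclass[12pt,reqno]{amsproc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{Voicu}{Voiculescu's Theorem}
\newtheorem*{HuaWhite}{The Hua--White Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\A}{\mathcal A}
\newcommand{\B}{\mathcal B}
\newcommand{\D}{\mathcal D}
\newcommand{\F}{\mathcal F}
\newcommand{\GG}{\mathcal G}
\newcommand{\HH}{\mathcal H}
\newcommand{\J}{\mathcal J}
\newcommand{\K}{\mathcal K}
\newcommand{\LL}{\mathcal L}
\newcommand{\M}{\mathcal M}
\newcommand{\N}{\mathcal N}
\newcommand{\PP}{\mathcal P}
\newcommand{\R}{\mathcal R}
\newcommand{\X}{\mathcal X}
\newcommand{\Z}{\mathcal Z}
\newcommand{\CCC}{\mathbb C}
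\newcommand{\NNN}{\mathbb N}
\newcommand{\TTT}{\mathbb T}
\newcommand{\Cs}{\texorpdfstring{${\rm C}^{\ast}$}{C*}}

\begin{document}

\title[Approximate equivalence of representations]{Approximate equivalence of representations of separable \Cs-algebras into von Neumann algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a non-commutative Weyl--von Neumann theorem for all separable unital \Cs-algebras and all countably decomposable von Neumann algebras. Two representations that are approximately unitarily equivalent in the weak$^*$ topology are asymptotically unitarily equivalent in norm, with compact errors in the semifinite case. We also obtain versions for normed ideals and for approximate summands. It follows that rank classifies the representations of a separable nuclear \Cs-algebra into any von Neumann algebra, without the universal coefficient theorem, and that every McDuff factor is separably $\Z$-stable.
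\end{abstract}

\maketitle

\section{Introduction}

By results of Weyl \cite{Weyl} from 1909 and von Neumann \cite{Von} from 1935, a self-adjoint operator on a separable Hilbert space $\HH$ becomes diagonal after a small compact perturbation. Berg \cite{Berg} showed in 1971 that the same is true of normal operators. In 1976, Voiculescu \cite{Voi2} replaced the single operator by a representation of a separable \Cs-algebra. He later treated perturbations from smaller normed ideals as well \cite{Voi}.

To state his theorem, let $\phi$ and $\psi$ be unital $*$-homomorphisms from a separable unital \Cs-algebra $\A$ into a von Neumann algebra $\M$. We write $\phi\sim_a\psi$ if there are unitaries $u_n\in\M$ with
\[
\lim_{n\to\infty}\|u_n^*\phi(a)u_n-\psi(a)\|=0,\qquad\forall\ a\in\A.
\]
We write $\phi\sim_\A\psi \mod \K$ if, in addition, all these differences can be taken in a given ideal $\K$. The weaker relation $\phi\sim_w\psi$ means that each of the two maps is a pointwise weak$^*$ limit of unitary conjugates of the other. With the complements due to Hadwin \cite{Hadwin1}, the theorem takes the following form (see \cite[Theorem II.5.8]{Davidson}).

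\begin{Voicu}
For unital representations $\phi,\psi$ of a separable unital \Cs-algebra $\A$ on a separable Hilbert space $\HH$, these four conditions are equivalent:
\begin{enumerate}
\item $\phi\sim_w\psi$;
\item $\phi\sim_a\psi$;
\item $\phi\sim_\A\psi\mod\K(\HH)$;
\item $\operatorname{rank}\phi(a)=\operatorname{rank}\psi(a)$ for all $a\in\A$.
\end{enumerate}
\end{Voicu}

Hadwin \cite{Hadwin1} also showed that an inequality between ranks characterizes the approximate direct summands of a representation.

Two lines of work carry these results from $\B(\HH)$ to other von Neumann algebras. The first concerns (2)$\Rightarrow$(3) in a countably decomposable, properly infinite, semifinite factor $(\M,\tau)$, with its ideal $\K(\M,\tau)$ of compact operators. This implication was proved for commutative algebras by Hadwin and Shi \cite{HS}, for AF algebras by Wen, Fang and Shi \cite{WFS}, for AH algebras by Shen and Shi \cite{SS}, and for ASH algebras by Li, Hadwin and Liu \cite{LHL}. The introduction of \cite{LHL} asks whether it holds for every separable \Cs-algebra. Related absorption theorems were proved by Li, Shen and Shi \cite{LSS} for nuclear algebras, and by Hadwin, Ma and Shen \cite{HMS} for, among others, representations into a type I subfactor.

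The second line, begun by Ding and Hadwin \cite{DH}, concerns (4)$\Rightarrow$(2). Here the rank of $x\in\M$ is the Murray--von Neumann class of its range projection $R(x)$. Ding and Hadwin treated AH algebras. For ASH algebras, \cite{LHL} treats finite von Neumann algebras and countably decomposable ${\rm II}_\infty$ factors. Giordano and Ng \cite{GN} treated full representations of nuclear algebras into countably decomposable, properly infinite algebras. When $\A$ is nuclear or $\M$ is injective, Ciuperca, Giordano, Ng and Niu \cite{CGNN} proved the weaker implication (4)$\Rightarrow$(1). The strongest earlier result in norm that we know for ${\rm II}_1$ factors comes from $KK$-theory, and for nuclear domains it reads as follows.

\begin{HuaWhite}[\cite{HW}]
Let $\A$ be a separable, unital, nuclear \Cs-algebra satisfying the universal coefficient theorem (UCT). Two injective unital $*$-homomorphisms $\phi,\psi$ from $\A$ into a ${\rm II}_1$ factor $(\N,\tau)$ with $\tau\circ\phi=\tau\circ\psi$ satisfy $\phi\sim_a\psi$.
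\end{HuaWhite}

Our aim is to prove the equivalence of (1), (2) and (3) with no structural assumption on $\A$. The method of \cite{SS,LHL} splits a representation into a compact part and an essential part, and each part presents an obstacle. The compact part is handled by finite-dimensional norm approximations in $\A^{**}$, and the essential part by an absorption theorem for nuclear algebras. Neither tool is available in general.

We therefore make no such splitting. We show instead that a contraction which almost intertwines two vectors can be replaced, at those vectors, by a unitary which almost commutes with $\A$ in norm. Infinite products of such unitaries move a representation only slightly in norm, and they turn a sequence of approximate intertwiners into a strongly convergent one.

Two earlier ideas are adapted here. The passage from strong to norm estimates uses Arveson's quasicentral approximate units \cite{Arv} in the manner of the central surjectivity theorem of Kirchberg and R{\o}rdam \cite[Theorem 3.3]{KiRo}, which extends a result of Sato. The back-and-forth construction follows the pattern used for pure states by Futamura, Kataoka and Kishimoto \cite{FKK} and by Kishimoto, Ozawa and Sakai \cite{KOS}.

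Section 2 fixes notation and quotes two standard tools. In Section 3 we prove the local lemmas and characterize the approximate summands of an arbitrary representation into a countably decomposable von Neumann algebra (Theorem \ref{summand}). For finite algebras this gives:

\medskip
\noindent\textsc{Theorem} \ref{finite}.
\emph{Let $\N$ be a countably decomposable finite von Neumann algebra, $p\in\N$ a projection, and $\A$ a separable unital \Cs-algebra. Let $\pi:\A\to\N$ and $\rho:\A\to p\N p$ be unital $*$-homomorphisms such that $\pi(\A)''$ is injective and $R(\rho(a))\precsim R(\pi(a))$ for all $a\in\A$. Then $\rho\oplus\gamma\sim_a\pi$ for some unital $*$-homomorphism $\gamma:\A\to p^\perp\N p^\perp$.}
\medskip

This extends the summand theorems of \cite{SS,LHL} from AH and ASH algebras to all nuclear algebras. The case $p=I$ removes both the UCT and the injectivity of the maps from the Hua--White theorem. We do not address the results of \cite{HW} on norm ultraproducts.

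Section 4 contains the main theorem:

\medskip
\noindent\textsc{Theorem} \ref{main}.
\emph{Let $\M$ be a countably decomposable von Neumann algebra and $\K$ a norm-closed, weak$^*$-dense, two-sided ideal of $\M$. For unital $*$-homomorphisms $\phi,\psi$ from a separable unital \Cs-algebra $\A$ into $\M$, the following are equivalent:
\begin{enumerate}
\item[(i)] $\phi\sim_w\psi$;
\item[(ii)] $\phi\sim_a\psi$;
\item[(iii)] $\phi\sim_\A\psi\mod\K$;
\item[(iv)] there is a norm-continuous path $\{v_t\}_{t\ge0}$ of unitaries in $\M$, with $v_t-v_0\in\K$, such that for each $a\in\A$ the operators $v_t^*\phi(a)v_t-\psi(a)$ lie in $\K$ and tend to $0$ in norm as $t\to\infty$.
\end{enumerate}}
\medskip

For $\K=\K(\M,\tau)$, the implication (ii)$\Rightarrow$(iii) contains the main theorem of \cite{SS} and answers the question of \cite{LHL}. The choice $\K=\M$ shows that weak$^*$ and norm approximate equivalence coincide in countably decomposable algebras of every type. We deduce the theorem from a version for normed ideals (Theorem \ref{normed}).

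In Section 5 we combine it with \cite{CGNN} to obtain the rank criterion:

\medskip
\noindent\textsc{Theorem} \ref{rank}.
\emph{Let $\phi,\psi$ be unital $*$-homomorphisms from a separable unital \Cs-algebra $\A$ into an arbitrary von Neumann algebra $\M$. Assume that $\A$ is nuclear or $\M$ is injective. Then $\phi\sim_a\psi$ if and only if $R(\phi(a))\sim R(\psi(a))$ for all $a\in\A$.}
\medskip

We end with an application that needs non-nuclear domains (Theorem \ref{mcduff}). Every McDuff factor is separably $\Z$-stable, and its reducible operators are norm dense. For the hyperfinite ${\rm II}_1$ factor, the first assertion is recorded as open in \cite{HW}; see \cite[Problem XCIV]{STW}. The second disproves \cite[Conjecture 1.1]{HMS}, according to which the reducible operators are nowhere dense in every finite factor with separable predual.

\section{Preliminary}

Throughout, $\A$ is a separable unital \Cs-algebra, and $\M$ is a von Neumann algebra with identity $I$ acting on a Hilbert space $\HH$, which need not be separable. We write $[x,y]=xy-yx$, and SOT stands for the strong operator topology. On bounded subsets of $\M$ this topology does not depend on the faithful normal representation.

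If $\M$ is countably decomposable, it has a faithful normal state. We then choose $\HH$ to contain a separating unit vector $\xi$ for $\M$. Since $\M'\xi$ is dense in $\HH$, a bounded sequence $\{x_n\}$ in $\M$ is SOT-convergent as soon as $\{x_n\xi\}$ converges.

\begin{definition}\label{equiv}
Let $\phi,\psi:\A\to\M$ be unital $*$-homomorphisms and $\K$ a norm-closed two-sided ideal of $\M$.
\begin{enumerate}
\item[(a)] We write $\phi\sim_\A\psi\mod\K$ if there are unitaries $u_n\in\M$ such that, for each $a\in\A$, the operators $u_n^*\phi(a)u_n-\psi(a)$ lie in $\K$ and tend to $0$ in norm. For $\K=\M$ this is the relation $\phi\sim_a\psi$.
\item[(b)] We write $\phi\sim_w\psi$ if there are nets $\{u_\alpha\}$ and $\{v_\beta\}$ of unitaries in $\M$ such that $u_\alpha^*\phi(a)u_\alpha\to\psi(a)$ and $v_\beta^*\psi(a)v_\beta\to\phi(a)$ in the weak$^*$ topology for each $a\in\A$.
\end{enumerate}
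\end{definition}

For a pair of unital $*$-homomorphisms, (a) agrees with the notion used in \cite{SS,LSS}. Part (b) is \cite[Definition 1.1(c)]{CGNN}.

\begin{definition}
A \emph{normed ideal} of $\M$ is a two-sided ideal $\J$ together with a complete norm $\Phi$ on $\J$ such that
\[
\|x\|\le\Phi(x),\qquad \Phi(bxc)\le\|b\|\,\Phi(x)\,\|c\|,\qquad\forall\ x\in\J,\ b,c\in\M.
\]
\end{definition}

By polar decomposition, $\J$ is self-adjoint and $\Phi(x^*)=\Phi(x)$. The word \emph{contraction} always refers to the operator norm.

\begin{remark}
Every norm-closed ideal is a normed ideal with $\Phi=\|\cdot\|$. If $\tau$ is a faithful, normal, semifinite, tracial weight on $\M$, then $\K(\M,\tau)$ denotes the norm-closed ideal generated by the projections of finite trace. It is weak$^*$-dense in $\M$. Further examples are the ideals $L^r(\M,\tau)\cap\M$, for $1\le r<\infty$, with $\Phi=\max\{\|\cdot\|,\|\cdot\|_r\}$; see \cite[Section 2.1]{LSS}.
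\end{remark}

The next condition is modelled on the vanishing of Voiculescu's quasicentral modulus \cite{Voi}.

\begin{definition}
Let $(\J,\Phi)$ be a normed ideal of $\M$ and $\X$ a self-adjoint subset of $\A$. A unital $*$-homomorphism $\pi:\A\to\M$ is \emph{$\Phi$-quasicentral on $\X$} if there is a net of positive contractions $e_\alpha\in\J$ such that $e_\alpha\to I$ in SOT and $\Phi([e_\alpha,\pi(a)])\to0$ for every $a\in\X$.
\end{definition}

The proof of the main theorem relies on the following two classical results. The second is Palmer's form of the Russo--Dye theorem.

\begin{theorem}[{\cite[Theorem 1]{Arv}}]\label{arveson}
A closed two-sided ideal $\D$ of a \Cs-algebra $\mathcal E$ has an approximate unit $\{f_\alpha\}$ of positive contractions such that $\|[f_\alpha,b]\|\to0$ for every $b\in\mathcal E$.
\end{theorem}

\begin{theorem}[\cite{Palmer}]\label{palmer}
The closed unit ball of a unital \Cs-algebra is the norm-closed convex hull of the unitaries $e^{ih}$ with $h$ self-adjoint.
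\end{theorem}

\begin{remark}\label{automatic}
An approximate unit of a norm-closed, weak$^*$-dense ideal $\K$ of $\M$ converges to $I$ in SOT. Hence, for $(\J,\Phi)=(\K,\|\cdot\|)$, Theorem \ref{arveson} shows that every unital $*$-homomorphism $\A\to\M$ is $\Phi$-quasicentral on all of $\A$.
\end{remark}

We close the section with two elementary computations.

\begin{lemma}\label{exp}
Let $(\J,\Phi)$ be a normed ideal of $\M$, let $h=h^*\in\J$, and let $b\in\M$. Then $e^{ih}-I$ and $e^{-ih}be^{ih}-b$ lie in $\J$, and
\[
\Phi(e^{-ih}be^{ih}-b)\le\Phi([h,b]).
\]
\end{lemma}

\begin{proof}
The power series shows that $e^{ih}-I\in h\M\subseteq\J$. Differentiation gives
\[
e^{-ih}be^{ih}-b=-i\int_0^1e^{-irh}[h,b]e^{irh}\,dr.
\]
The integrand is $\Phi$-continuous, and its $\Phi$-norm is $\Phi([h,b])$. So the integral converges in $(\J,\Phi)$ and satisfies the stated bound.
\end{proof}

\begin{lemma}\label{weak-strong}
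Let $p\in\M$ be a projection, and let $\pi:\A\to\M$ and $\rho:\A\to p\M p$ be unital $*$-homomorphisms. Let $\{c_\alpha\}$ be a net of contractions in $\M p$ with $c_\alpha^*\pi(a)c_\alpha\to\rho(a)$ in the weak$^*$ topology for all $a\in\A$. Then, in SOT,
\[
c_\alpha^*c_\alpha\to p\quad\text{and}\quad \pi(a)c_\alpha-c_\alpha\rho(a)\to0,\qquad\forall\ a\in\A.
\]
\end{lemma}

\begin{proof}
The positive contractions $p-c_\alpha^*c_\alpha$ tend to $0$ weakly, and hence strongly. For $\eta\in\HH$, the number $\|(\pi(a)c_\alpha-c_\alpha\rho(a))\eta\|^2$ equals
\[
\langle c_\alpha^*\pi(a^*a)c_\alpha\eta,\eta\rangle-2\operatorname{Re}\langle c_\alpha^*\pi(a)c_\alpha\eta,\rho(a)\eta\rangle+\langle c_\alpha^*c_\alpha\rho(a)\eta,\rho(a)\eta\rangle.
\]
Each of the three inner products tends to $\|\rho(a)\eta\|^2$.
\end{proof}

\section{Representations of separable \Cs-algebras and their approximate summands}

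The first three lemmas of this section hold in every von Neumann algebra, and they are used again in Section 4. They concern the following relation between vectors.

\begin{definition}
Let $\pi:\A\to\M$ be a unital $*$-homomorphism, $\GG\subseteq\A$ a finite set and $\delta>0$. A unit vector $\eta\in\HH$ is \emph{$(\GG,\delta)$-linked} to a unit vector $\zeta\in\HH$ if some contraction $w\in\M$ satisfies
\[
\|w\pi(a)\eta-\pi(a)\zeta\|<\delta,\qquad\forall\ a\in\GG.
\]
\end{definition}

We first replace $w$ by a contraction which almost commutes with $\pi$ in norm.

\begin{lemma}\label{cutoff}
Let $\pi:\A\to\M$ be a unital $*$-homomorphism, $\F\subseteq\A$ a finite set and $\kappa>0$. There are a finite set $\GG\subseteq\A$ and $\delta>0$ with the following property. Whenever $\eta$ is $(\GG,\delta)$-linked to $\zeta$, there is a contraction $x\in\M$ such that
\begin{equation}\label{eq-cutoff}
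\|x\eta-\zeta\|<\kappa\quad\text{and}\quad\|[x,\pi(a)]\|<\kappa,\qquad\forall\ a\in\F.
\end{equation}
\end{lemma}

\begin{proof}
Suppose not. As $\A$ is separable, we can find unit vectors $\eta_k,\zeta_k$ and contractions $w_k\in\M$ such that
\begin{equation}\label{eq-seq}
\lim_{k\to\infty}\|w_k\pi(a)\eta_k-\pi(a)\zeta_k\|=0,\qquad\forall\ a\in\A,
\end{equation}
while for each $k$ no contraction satisfies \eqref{eq-cutoff} for the pair $(\eta_k,\zeta_k)$.

Regard $\pi(\A)$ as an algebra of constant sequences in $\ell^\infty(\NNN,\M)$. Put $w=(w_k)_k$ and
\[
\LL=\Big\{(y_k)_k\in\ell^\infty(\NNN,\M):\ \lim_{k\to\infty}\|y_k\pi(b)\eta_k\|=0\text{ for all }b\in\A\Big\}.
\]
This is a closed left ideal, and $\LL\,\pi(\A)\subseteq\LL$. Consequently the \Cs-algebra $\D=\LL\cap\LL^*$ is a closed two-sided ideal of the \Cs-algebra generated by $\D$ and $\pi(\A)$.

For $a,b\in\A$ we have
\[
[w_k,\pi(a)]\pi(b)\eta_k=\big(w_k\pi(ab)\eta_k-\pi(ab)\zeta_k\big)-\pi(a)\big(w_k\pi(b)\eta_k-\pi(b)\zeta_k\big).
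\]
By \eqref{eq-seq}, the element $d_a=[w,\pi(a)]$ lies in $\LL$, so $d_a^*d_a\in\D$. Thus $\|d_a(1-f_\alpha)\|\to0$ for every approximate unit $\{f_\alpha\}$ of $\D$. Theorem \ref{arveson} now gives a positive contraction $f=(f_k)_k\in\D$ with
\[
\|d_a(1-f)\|<\kappa/2\quad\text{and}\quad\|[f,\pi(a)]\|<\kappa/2,\qquad\forall\ a\in\F.
\]
Let $x_k=w_k(I-f_k)$, which is a contraction. The identity
\[
[w(1-f),\pi(a)]=d_a(1-f)-w[f,\pi(a)]
\]
shows that $\|[x_k,\pi(a)]\|<\kappa$ for all $k$ and all $a\in\F$. Moreover,
\[
\|x_k\eta_k-\zeta_k\|\le\|w_k\eta_k-\zeta_k\|+\|f_k\eta_k\|\longrightarrow0
\]
by \eqref{eq-seq} and because $f\in\LL$. So $x_k$ satisfies \eqref{eq-cutoff} for large $k$, a contradiction.
\end{proof}

Next we pass from a contraction to a unitary, keeping control of the commutators.

\begin{lemma}\label{unitarize}
For every $\theta>0$ there is a constant $C_\theta\ge1$ with the following property. Let $(\J,\Phi)$ be a normed ideal of $\M$, let $x\in\J$ be a contraction, and let $\eta,\zeta$ be unit vectors with $\|x\eta-\zeta\|\le\theta$. Then there are $h=h^*\in\J$ and $\lambda\in\TTT$ such that $\|\lambda e^{ih}\eta-\zeta\|\le2\sqrt\theta$ and
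\[
\Phi([h,b])\le C_\theta\max\{\Phi([x,b]),\Phi([x^*,b])\},\qquad\forall\ b\in\M.
\]
\end{lemma}

\begin{proof}
Consider the universal unital \Cs-algebra generated by a contraction $z$. By Theorem \ref{palmer}, it contains self-adjoint elements $k_1,\dots,k_m$ such that
\[
\Big\|z-\sum_{j=1}^m\mu_je^{ik_j}\Big\|<\theta
\]
for some $\mu_j\ge0$ with sum $1$. By density we may take $k_j=r_j1+q_j(z,z^*)$, where $r_j$ is real and $q_j$ is a self-adjoint non-commutative polynomial without constant term. These choices depend only on $\theta$.

Put $h_j=q_j(x,x^*)\in\J$. The universal property yields
\[
\sum_{j=1}^m\mu_j\operatorname{Re}\langle e^{ir_j}e^{ih_j}\eta,\zeta\rangle\ge\operatorname{Re}\langle x\eta,\zeta\rangle-\theta\ge1-2\theta.
\]
Hence $\operatorname{Re}\langle e^{ir_j}e^{ih_j}\eta,\zeta\rangle\ge1-2\theta$ for some $j$. With $h=h_j$ and $\lambda=e^{ir_j}$, this says that $\|\lambda e^{ih}\eta-\zeta\|^2\le4\theta$.

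If $y$ is a monomial of degree $d$ in $x$ and $x^*$, the Leibniz rule gives
\[
\Phi([y,b])\le d\max\{\Phi([x,b]),\Phi([x^*,b])\}.
\]
So we may take for $C_\theta$ any number at least $1$ which bounds, for each $j$, the degree of $q_j$ times the sum of the absolute values of its coefficients.
\end{proof}

Together, Lemma \ref{cutoff} and Lemma \ref{unitarize} give our principal tool.

\begin{lemma}\label{local}
Let $(\J,\Phi)$ be a normed ideal of $\M$, and let $\pi:\A\to\M$ be $\Phi$-quasicentral on a self-adjoint set $\X$. Fix a finite set $\F\subseteq\X$, a number $\epsilon>0$ and a unit vector $\eta$. There are a finite set $\GG\subseteq\A$ and $\delta>0$ with the following property. Whenever $\eta$ is $(\GG,\delta)$-linked to $\zeta$, there are $h=h^*\in\J$ and $\lambda\in\TTT$ such that
\[
\|\lambda e^{ih}\eta-\zeta\|<\epsilon\quad\text{and}\quad\Phi([h,\pi(a)])<\epsilon,\qquad\forall\ a\in\F.
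\]
If $\Phi$ is the operator norm, then $\GG$ and $\delta$ can be chosen independently of $\eta$.
\end{lemma}

\begin{proof}
We may assume that $\F=\F^*$. Put $\theta=\epsilon^2/5$ and $C=C_\theta$. Choose a positive contraction $e\in\J$ with
\[
\|e\eta-\eta\|<\theta/2\quad\text{and}\quad\Phi([e,\pi(a)])<\frac{\epsilon}{2C},\qquad\forall\ a\in\F.
\]
Let $\GG$ and $\delta$ be given by Lemma \ref{cutoff} for the set $\F$ and the number
\[
\kappa=\min\Big\{\frac\theta2,\ \frac{\epsilon}{2C\max\{1,\Phi(e)\}}\Big\}.
\]
If $\Phi$ is the operator norm, then $\Phi(e)\le1$, so $\kappa$, $\GG$ and $\delta$ do not depend on $\eta$.

Suppose that $\eta$ is $(\GG,\delta)$-linked to $\zeta$, and let $x$ be a contraction satisfying \eqref{eq-cutoff}. Then $xe$ is a contraction in $\J$ and $\|xe\eta-\zeta\|<\theta$. For $a\in\F$,
\[
\Phi([xe,\pi(a)])\le\|[x,\pi(a)]\|\,\Phi(e)+\Phi([e,\pi(a)])<\epsilon/C.
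\]
The same bound holds for $[(xe)^*,\pi(a)]=-[xe,\pi(a^*)]^*$. Since $2\sqrt\theta<\epsilon$, Lemma \ref{unitarize} applied to $xe$ provides $h$ and $\lambda$.
\end{proof}

We can now identify the approximate summands of a representation.

\begin{theorem}\label{summand}
Let $\M$ be countably decomposable, $\K$ a norm-closed, weak$^*$-dense, two-sided ideal of $\M$, and $p\in\M$ a projection. For unital $*$-homomorphisms $\pi:\A\to\M$ and $\rho:\A\to p\M p$, the following are equivalent:
\begin{enumerate}
\item[(i)] there is a net of contractions $c_\alpha\in\M$ with $c_\alpha^*\pi(a)c_\alpha\to\rho(a)$ in the weak$^*$ topology for all $a\in\A$;
\item[(ii)] there are a partial isometry $s\in\M$ with $s^*s=p$ and a unital $*$-homomorphism $\gamma:\A\to q\M q$, where $q=I-ss^*$, such that
\[
\pi\sim_\A s\rho(\cdot)s^*+\gamma(\cdot)\mod\K.
\]
\end{enumerate}
\end{theorem}

\begin{proof}
If unitaries $u_n$ implement (ii), then $c_n=u_ns$ satisfies (i).

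Assume (i). We may suppose that $p\ne0$ and, replacing $c_\alpha$ by $c_\alpha p$, that $c_\alpha\in\M p$. Let $\xi$ be a separating vector for $\M$, and put $\xi_0=p\xi/\|p\xi\|$. Then $\M'\xi_0$ is dense in $p\HH$, so an element of $\M p$ which annihilates $\xi_0$ is zero.

By Lemma \ref{weak-strong} and the separability of $\A$, there is a sequence of contractions $c_n\in\M p$ such that, for all $a\in\A$,
\begin{equation}\label{eq-cn}
\|(\pi(a)c_n-c_n\rho(a))\xi_0\|\to0,\qquad\|(c_n^*c_n-p)\rho(a)\xi_0\|\to0.
\end{equation}
In particular $\|c_n\xi_0\|\to1$. After discarding finitely many terms, put $\eta_n=c_n\xi_0/\|c_n\xi_0\|$. It follows from \eqref{eq-cn} that $c_n^*\pi(a)\eta_n\to\rho(a)\xi_0$, and then that
\begin{equation}\label{eq-mn}
\lim_{m,n\to\infty}\|c_mc_n^*\pi(a)\eta_n-\pi(a)\eta_m\|=0,\qquad\forall\ a\in\A.
\end{equation}

Let $\F_1\subseteq\F_2\subseteq\cdots$ be finite sets with dense union in $\A$. By Remark \ref{automatic}, Lemma \ref{local} applies to $(\K,\|\cdot\|)$. For $\F_n$ and $2^{-n}$ it gives a pair $(\GG_n,\delta_n)$ which does not depend on the vector. By \eqref{eq-mn}, we may pass to a subsequence of $\{c_n\}$ so that $\eta_n$ is $(\GG_n,\delta_n)$-linked to $\eta_{n+1}$ for every $n$. We obtain $h_n=h_n^*\in\K$ and $\lambda_n\in\TTT$ with
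\[
\|\lambda_ne^{ih_n}\eta_n-\eta_{n+1}\|<2^{-n}\quad\text{and}\quad\|[h_n,\pi(a)]\|<2^{-n},\qquad\forall\ a\in\F_n.
\]
Define $y_1=I$ and $y_{n+1}=\lambda_ne^{ih_n}y_n$. Then $\|y_{n+1}^*\eta_{n+1}-y_n^*\eta_n\|<2^{-n}$, so $\{y_n^*c_n\xi_0\}$ converges. Hence $y_n^*c_n$ converges in SOT to a contraction $s\in\M p$ with $\|s\xi_0\|=1$. The positive operator $p-s^*s$ annihilates $\xi_0$, and therefore $s^*s=p$.

By Lemma \ref{exp}, the operator $y_{n+1}^*\pi(a)y_{n+1}-y_n^*\pi(a)y_n$ lies in $\K$ for all $a\in\A$, and its norm is less than $2^{-n}$ for $a\in\F_n$. So the norm limit
\[
\pi'(a)=\lim_{n\to\infty}y_n^*\pi(a)y_n
\]
exists on a dense set, and hence on $\A$. It defines a unital $*$-homomorphism with $\pi\sim_\A\pi'\mod\K$. By \eqref{eq-cn},
\[
(\pi'(a)s-s\rho(a))\xi_0=\lim_{n\to\infty}y_n^*(\pi(a)c_n-c_n\rho(a))\xi_0=0.
\]
Thus $\pi'(a)s=s\rho(a)$ for all $a\in\A$. It follows that $ss^*$ commutes with $\pi'(\A)$, and (ii) holds with $\gamma(a)=\pi'(a)q$.
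\end{proof}

In a finite von Neumann algebra, condition (i) can often be checked by Connes' theorem \cite{Connes}. We use it in the following form: an injective finite von Neumann algebra with separable predual is generated by an increasing sequence of finite-dimensional unital $*$-subalgebras (see \cite[Chapter XVI]{Takesaki3}).

\begin{theorem}\label{finite}
Let $\N$ be a countably decomposable finite von Neumann algebra, $p\in\N$ a projection, and $\A$ a separable unital \Cs-algebra. Let $\pi:\A\to\N$ and $\rho:\A\to p\N p$ be unital $*$-homomorphisms such that $\pi(\A)''$ is injective and $R(\rho(a))\precsim R(\pi(a))$ for all $a\in\A$. Then $\rho\oplus\gamma\sim_a\pi$ for some unital $*$-homomorphism $\gamma:\A\to p^\perp\N p^\perp$.
\end{theorem}

\begin{proof}
Let $T$ be the center-valued trace of $\N$. Fix a faithful normal tracial state $\tau$, and write $\|x\|_2=\tau(x^*x)^{1/2}$. Every positive $x\in\N$ is the norm limit of the finite sums $\frac1n\sum_{k\ge1}R((x-\frac kn)_+)$. So the hypothesis on ranks gives
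\begin{equation}\label{eq-trace}
T(\rho(a))\le T(\pi(a)),\qquad\forall\ a\in\A_+.
\end{equation}
By weak$^*$ continuity, the normal extensions $\tilde\rho$ and $\tilde\pi$ satisfy the same inequality on $(\A^{**})_+$. Since $T$ is faithful, $\ker\tilde\pi\subseteq\ker\tilde\rho$. Writing $\PP=\pi(\A)''$, we obtain a unital $*$-homomorphism $\sigma:\PP\to p\N p$ with $\sigma\circ\pi=\rho$ and $T\circ\sigma\le T$ on $\PP_+$. In particular, $\|\sigma(x)\|_2\le\|x\|_2$ for $x\in\PP$, and $\sigma(e)\precsim e$ in $\N$ for each projection $e\in\PP$.

Fix a finite set $\F\subseteq\A$ and $\epsilon>0$. The algebra $\PP$ is countably generated and has a faithful normal state, so its predual is separable. By Connes' theorem, there are a finite-dimensional unital $*$-subalgebra $\B\subseteq\PP$ and elements $b_a\in\B$ with $\|\pi(a)-b_a\|_2<\epsilon$ for $a\in\F$. Let $\{e^{(k)}_{ij}\}$ be matrix units for $\B$. Choose $w_k\in\N$ with $w_k^*w_k=\sigma(e^{(k)}_{11})$ and $w_kw_k^*\le e^{(k)}_{11}$, and put
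\[
c=\sum_{k,i}e^{(k)}_{i1}\,w_k\,\sigma(e^{(k)}_{1i}).
\]
Then $c^*bc=\sigma(b)$ for all $b\in\B$. Hence $c^*c=p$, and for $a\in\F$,
\[
\|c^*\pi(a)c-\rho(a)\|_2\le\|c^*(\pi(a)-b_a)c\|_2+\|\sigma(b_a-\pi(a))\|_2<2\epsilon.
\]
On bounded sets, $\|\cdot\|_2$-convergence implies weak$^*$ convergence. So condition (i) of Theorem \ref{summand} holds.

Applying that theorem with $\K=\N$, we get $\pi\sim_a s\rho(\cdot)s^*+\gamma_0(\cdot)$ for suitable $s$ and $\gamma_0$. As $\N$ is finite, there is a unitary $u\in\N$ with $up=s$. Take $\gamma=u^*\gamma_0(\cdot)u$.
\end{proof}

\begin{remark}
The algebra $\pi(\A)''$ is injective whenever $\A$ is nuclear or $\N$ is injective. The ranks entered the proof only through \eqref{eq-trace}. Taking $p=I$, we see that two unital $*$-homomorphisms from a separable nuclear \Cs-algebra into a ${\rm II}_1$ factor are approximately unitarily equivalent in norm as soon as they induce the same trace.

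For maps into the hyperfinite ${\rm II}_1$ factor this holds for every separable $\A$. The inequivalent representations of ${\rm C}^*(\mathbb F_2)$ with equal traces, mentioned in the introduction of \cite{SS}, therefore cannot take values in that factor; compare \cite[Proposition 2.1]{CGNN}.
\end{remark}

\section{Representations of separable \Cs-algebras to countably decomposable von Neumann algebras}

When $\M$ is infinite, the operator $s$ of Theorem \ref{summand} may fail to be unitary even if $p=I$. To obtain a unitary, we correct the two representations alternately. This requires control of two vectors at each step.

\begin{lemma}\label{two}
Let $\pi$, $(\J,\Phi)$, $\X$, $\F$ and $\epsilon$ be as in Lemma \ref{local}, and let $S=\{\eta_1,\eta_2\}$ be a set of unit vectors. There are a finite set $\GG\subseteq\A$ and $\delta>0$ with the following property. If $w\in\M$ is a unitary and
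\[
\|[w,\pi(a)]\eta\|<\delta,\qquad\forall\ a\in\GG,\ \eta\in S,
\]
then there are $h=h^*\in\J$ and $\lambda\in\TTT$ such that
\[
\|(e^{ih}-\lambda w)\eta\|<\epsilon\quad\text{and}\quad\Phi([h,\pi(a)])<\epsilon,\qquad\forall\ \eta\in S,\ a\in\F.
\]
\end{lemma}

\begin{proof}
Let $\M$ act diagonally on $\HH\oplus\HH$. Take $\GG$ and $\delta$ from Lemma \ref{local} for $\F$, $\epsilon/2$ and the unit vector $\hat\eta=2^{-1/2}(\eta_1,\eta_2)$. The assumption on $w$ implies that $\hat\eta$ is $(\GG,\delta)$-linked to $w\hat\eta$. So there are $h$, with the required commutator bounds, and $\mu\in\TTT$ such that $\|(\mu e^{ih}-w)\hat\eta\|<\epsilon/2$. Put $\lambda=\bar\mu$.
\end{proof}

The next theorem is the version for normed ideals. Results of this kind were proved for $\B(\HH)$ in \cite{Voi}, and for nuclear algebras in semifinite factors, as absorption theorems, in \cite[Section 5]{LSS}.

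\begin{theorem}\label{normed}
Let $\M$ be countably decomposable, $(\J,\Phi)$ a normed ideal of $\M$, and $\X$ a countable self-adjoint subset of $\A$. Let $\phi,\psi:\A\to\M$ be unital $*$-homomorphisms which are $\Phi$-quasicentral on $\X$ and satisfy $\phi\sim_w\psi$.

Then there is a norm-continuous path $\{v_t\}_{t\ge0}$ of unitaries in $\M$ such that, for all $t\ge0$ and $a\in\X$,
\[
v_t-v_0\in\J,\qquad v_t^*\phi(a)v_t-\psi(a)\in\J,
\]
and
\[
\lim_{t\to\infty}\Phi\big(v_t^*\phi(a)v_t-\psi(a)\big)=0,\qquad\forall\ a\in\X.
\]
\end{theorem}

\begin{proof}
Let $\xi$ be a separating unit vector for $\M$, and let $\F_1\subseteq\F_2\subseteq\cdots$ be finite sets with union $\X$. Put $\pi_n=\phi$ for odd $n$ and $\pi_n=\psi$ for even $n$. By Lemma \ref{weak-strong} with $p=I$, the relation $\phi\sim_w\psi$ has the following consequence.
\begin{enumerate}
\item[$(*)$] For each $n$ there is a net of unitaries $u\in\M$ along which $u\pi_n(a)-\pi_{n+1}(a)u\to0$ in SOT for all $a\in\A$.
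\end{enumerate}

\medskip
\noindent\emph{Step 1. The inductive construction.}
Start with $u_0=y_0=y_1=y_2=I$, $S_0=\GG_0=\varnothing$ and $\delta_0=1$. At the beginning of stage $n\ge1$, the unitaries $u_0,\dots,u_{n-1}$ and $y_0,\dots,y_n$ are known. Define
\begin{equation}\label{eq-S}
S_n=\{y_n\xi,\ u_{n-1}y_{n-1}\xi\}.
\end{equation}
Let $(\GG_n,\delta_n)$ be given by Lemma \ref{two} for $\pi_n$, $\F_n$, $2^{-n}$ and $S_n$. Enlarging $\GG_n$ and decreasing $\delta_n$, we arrange that $\GG_n\supseteq\GG_{n-1}\cup\F_n$ and $\delta_n\le\delta_{n-1}/2$. By $(*)$, choose a unitary $u_n\in\M$ such that
\begin{equation}\label{eq-u}
\|(u_n\pi_n(a)-\pi_{n+1}(a)u_n)\eta\|<\delta_n/2,\qquad\forall\ a\in\GG_n,\ \eta\in S_n\cup u_{n-1}S_{n-1}.
\end{equation}
If $n=1$, the stage ends here. If $n\ge2$, then $\pi_{n+1}=\pi_{n-1}$, so
\begin{align*}
[u_nu_{n-1},\pi_{n-1}(a)]={}&u_n\big(u_{n-1}\pi_{n-1}(a)-\pi_n(a)u_{n-1}\big)\\
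&+\big(u_n\pi_n(a)-\pi_{n+1}(a)u_n\big)u_{n-1}.
\end{align*}
Using \eqref{eq-u} at stages $n-1$ and $n$, we find
\[
\|[u_nu_{n-1},\pi_{n-1}(a)]\eta\|<\delta_{n-1},\qquad\forall\ a\in\GG_{n-1},\ \eta\in S_{n-1}.
\]
By the choice of $(\GG_{n-1},\delta_{n-1})$, Lemma \ref{two} applies to $w=u_nu_{n-1}$. It gives a self-adjoint $h_{n-1}\in\J$ and $\lambda\in\TTT$. Replace $u_n$ by $\lambda u_n$, which does not affect \eqref{eq-u}, and put $y_{n+1}=e^{ih_{n-1}}y_{n-1}$. This ends stage $n$.

For every $n\ge1$, the construction yields $y_{n+2}=e^{ih_n}y_n$ and
\begin{align}
\|(u_{n+1}u_n-e^{ih_n})\eta\|&<2^{-n},\qquad\forall\ \eta\in S_n,\label{eq-h1}\\
\Phi([h_n,\pi_n(a)])&<2^{-n},\qquad\forall\ a\in\F_n.\label{eq-h2}
\end{align}

\medskip
\noindent\emph{Step 2. A unitary limit.}
Let $z_n=y_{n+1}^*u_ny_n$ for $n\ge0$. For $n\ge1$ we have
\[
z_{n+1}z_n-I=y_{n+2}^*(u_{n+1}u_n-e^{ih_n})y_n.
\]
By \eqref{eq-S}, both $y_n\xi$ and $y_nz_{n-1}\xi=u_{n-1}y_{n-1}\xi$ belong to $S_n$. So \eqref{eq-h1} gives
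\begin{equation}\label{eq-z}
\|(z_{n+1}z_n-I)\xi\|<2^{-n},\qquad\|(z_{n+1}z_n-I)z_{n-1}\xi\|<2^{-n}.
\end{equation}
From the identity
\[
z_{n+1}-z_{n-1}=z_{n+1}(I-z_nz_{n-1})+(z_{n+1}z_n-I)z_{n-1}
\]
we deduce that $\|(z_{n+1}-z_{n-1})\xi\|<3\cdot2^{-n}$ for $n\ge2$. Hence the SOT-limits $z=\lim_kz_{2k+1}$ and $z'=\lim_kz_{2k}$ exist, and they are isometries in $\M$. Multiplication is SOT-continuous on bounded sets. So the first inequality in \eqref{eq-z}, for even $n$, gives $zz'\xi=\xi$. Thus $zz'=I$, and $z$ is unitary.

\medskip
\noindent\emph{Step 3. An exact intertwining.}
For $a\in\X$, put $\sigma_n(a)=y_n^*\pi_n(a)y_n$. By Lemma \ref{exp}, $y_n-I\in\J$, so $\sigma_n(a)-\pi_n(a)\in\J$. The same lemma and \eqref{eq-h2} give, for $a\in\F_n$,
\[
\Phi(\sigma_{n+2}(a)-\sigma_n(a))=\Phi\big(e^{-ih_n}\pi_n(a)e^{ih_n}-\pi_n(a)\big)<2^{-n}.
\]
As $\J$ is complete, for each $a\in\X$ there are $\phi'(a)\in\phi(a)+\J$ and $\psi'(a)\in\psi(a)+\J$ with
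\begin{equation}\label{eq-lim}
\Phi(\sigma_{2k+1}(a)-\phi'(a))\to0,\qquad\Phi(\sigma_{2k+2}(a)-\psi'(a))\to0.
\end{equation}
These limits also hold in the operator norm. Now
\[
z_n\sigma_n(a)-\sigma_{n+1}(a)z_n=y_{n+1}^*\big(u_n\pi_n(a)-\pi_{n+1}(a)u_n\big)y_n.
\]
Applied to $\xi$, the right side tends to $0$ by \eqref{eq-u}, because $y_n\xi\in S_n$. Letting $n\to\infty$ through odd integers, we get $(z\phi'(a)-\psi'(a)z)\xi=0$. Therefore
\begin{equation}\label{eq-exact}
z\phi'(a)z^*=\psi'(a),\qquad\forall\ a\in\X.
\end{equation}

\medskip
\noindent\emph{Step 4. The path.}
For an integer $k\ge0$ and $0\le r\le1$, define
\[
\alpha_{k+r}=e^{irh_{2k+1}}y_{2k+1},\qquad\beta_{k+r}=e^{irh_{2k+2}}y_{2k+2}.
\]
These are norm-continuous paths of unitaries in $I+\J$ which start at $I$. For $a\in\F_{2k+1}$, Lemma \ref{exp} and \eqref{eq-h2} give
\[
\Phi\big(\alpha_{k+r}^*\phi(a)\alpha_{k+r}-\sigma_{2k+1}(a)\big)<2^{-2k-1},
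\]
and similarly for $\beta$, $\psi$ and $\sigma_{2k+2}$. In view of \eqref{eq-lim}, for each $a\in\X$ the operators
\[
\Delta_t(a)=\alpha_t^*\phi(a)\alpha_t-\phi'(a),\qquad\Delta'_t(a)=\beta_t^*\psi(a)\beta_t-\psi'(a)
\]
lie in $\J$ and tend to $0$ in the norm $\Phi$.

Put $v_t=\alpha_tz^*\beta_t^*$. Then $v_t-v_0=v_t-z^*\in\J$, and \eqref{eq-exact} shows that
\[
v_t^*\phi(a)v_t-\psi(a)=\beta_t\big(z\Delta_t(a)z^*-\Delta_t'(a)\big)\beta_t^*.
\]
The remaining assertions follow from this formula.
\end{proof}

\begin{remark}
If $\phi$ is $\Phi$-quasicentral on $\X$, then the same condition on $\psi$ is necessary for the conclusion of Theorem \ref{normed}. Indeed, for a positive contraction $e\in\J$,
\[
\Phi([v_t^*ev_t,\psi(a)])\le\Phi([e,\phi(a)])+2\Phi(v_t^*\phi(a)v_t-\psi(a)).
\]
\end{remark}

For the operator norm the quasicentrality hypothesis is automatic, and we arrive at the main theorem.

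\begin{theorem}\label{main}
Let $\M$ be a countably decomposable von Neumann algebra and $\K$ a norm-closed, weak$^*$-dense, two-sided ideal of $\M$. For unital $*$-homomorphisms $\phi,\psi$ from a separable unital \Cs-algebra $\A$ into $\M$, the following are equivalent:
\begin{enumerate}
\item[(i)] $\phi\sim_w\psi$;
\item[(ii)] $\phi\sim_a\psi$;
\item[(iii)] $\phi\sim_\A\psi\mod\K$;
\item[(iv)] there is a norm-continuous path $\{v_t\}_{t\ge0}$ of unitaries in $\M$, with $v_t-v_0\in\K$, such that for each $a\in\A$ the operators $v_t^*\phi(a)v_t-\psi(a)$ lie in $\K$ and tend to $0$ in norm as $t\to\infty$.
\end{enumerate}
In particular, one may take $\K=\K(\M,\tau)$ for any faithful, normal, semifinite, tracial weight $\tau$ on $\M$.
\end{theorem}

\begin{proof}
The implications (iv)$\Rightarrow$(iii)$\Rightarrow$(ii)$\Rightarrow$(i) follow from Definition \ref{equiv}. Assume (i), and let $\X$ be a countable dense self-adjoint subset of $\A$. By Remark \ref{automatic}, Theorem \ref{normed} applies with $(\J,\Phi)=(\K,\|\cdot\|)$. It gives (iv) for $a\in\X$. The linear maps $a\mapsto v_t^*\phi(a)v_t-\psi(a)$ have norm at most $2$, and $\K$ is closed. So (iv) holds for every $a\in\A$.
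\end{proof}

\begin{remark}
Countable decomposability cannot be omitted, even for $\A=C[0,1]$ and a type I factor. Let $d_1,d_2$ be diagonal operators on $\ell^2$ whose sets of eigenvalues are disjoint dense subsets of $[0,1]$, and let $\HH_0$ be non-separable. The operators $d_1\otimes I$ and $d_2\otimes I$ on $\ell^2\otimes\HH_0$ are approximately unitarily equivalent, since $d_1$ and $d_2$ are. Suppose that $k=u^*(d_1\otimes I)u-d_2\otimes I$ were compact for some unitary $u$. Then $(\ker k)^\perp$ would be separable, so $\ker k$ would contain an eigenvector of $d_2\otimes I$. This would give $d_1$ and $d_2$ a common eigenvalue.
\end{remark}

\begin{corollary}\label{twonorm}
Let $\N$ be a von Neumann algebra with a faithful normal tracial state, and let $\phi,\psi:\A\to\N$ be unital $*$-homomorphisms. If there are unitaries $u_n\in\N$ with $\|u_n^*\phi(a)u_n-\psi(a)\|_2\to0$ for all $a\in\A$, then $\phi\sim_a\psi$.
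\end{corollary}

\begin{proof}
By unitary invariance, also $\|u_n\psi(a)u_n^*-\phi(a)\|_2\to0$. Hence $\phi\sim_w\psi$, and Theorem \ref{main} applies with $\K=\N$.
\end{proof}

\section{Representations of nuclear \Cs-algebras, and McDuff factors}

To pass from ranks to weak$^*$ equivalence, we quote the following case of \cite[Theorem 1.2]{CGNN}. That theorem is stated for semidiscrete algebras, which are the same as injective ones.

\begin{theorem}[Ciuperca--Giordano--Ng--Niu]\label{cgnn}
Let $\M$ be countably decomposable, and assume that $\A$ is nuclear or $\M$ is injective. If unital $*$-homomorphisms $\phi,\psi:\A\to\M$ satisfy $R(\phi(a))\sim R(\psi(a))$ for all $a\in\A_+$, then $\phi\sim_w\psi$.
\end{theorem}

The reduction to countably decomposable algebras uses two standard facts, whose proofs we include. For a positive $x\in\M$ and $t\ge0$, let $E_t(x)=R((x-t)_+)$ be the spectral projection of $x$ for $(t,\infty)$.

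\begin{lemma}\label{lsc}
Let $x,y\in\M$ be positive and let $q\in\M$ be a projection.
\begin{enumerate}
\item If $\|x-y\|<\epsilon$, then $E_{t+\epsilon}(x)\precsim E_t(y)$ for all $t\ge0$.
\item If $E_t(x)\precsim q$ for all $t>0$, then $R(x)\precsim q$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) A unit vector $\eta$ in the range of $E_{t+\epsilon}(x)\wedge E_t(y)^\perp$ would satisfy $\langle(x-y)\eta,\eta\rangle\ge\epsilon$. So this infimum is zero, and Kaplansky's formula gives the claim.

(2) Put $p_0=0$ and $p_n=E_{1/n}(x)$. It suffices to find orthogonal projections $q_n\le q$ with $q_n\sim p_n-p_{n-1}$. After a central decomposition, $q$ is properly infinite or finite. In the first case $q$ dominates infinitely many orthogonal copies of itself, and the claim is clear. In the second case, suppose that $q_1,\dots,q_{n-1}$ have been chosen. Take $w\in\M$ with $w^*w=p_n$ and $ww^*\le q$. The projections $wp_{n-1}w^*$ and $q_1+\dots+q_{n-1}$ are equivalent in the finite algebra $q\M q$, so their complements in $q$ are equivalent. Hence $p_n-p_{n-1}\precsim q-(q_1+\dots+q_{n-1})$, and $q_n$ can be chosen.
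\end{proof}

\begin{theorem}\label{rank}
Let $\phi,\psi$ be unital $*$-homomorphisms from a separable unital \Cs-algebra $\A$ into an arbitrary von Neumann algebra $\M$. Assume that $\A$ is nuclear or $\M$ is injective. Then $\phi\sim_a\psi$ if and only if $R(\phi(a))\sim R(\psi(a))$ for all $a\in\A$.
\end{theorem}

\begin{proof}
Since $R(x)=R(xx^*)$, only positive $a$ need be considered. Suppose that $\phi\sim_a\psi$. By Lemma \ref{lsc}(1), $E_t(\phi(a))\precsim R(\psi(a))$ for all $t>0$. Lemma \ref{lsc}(2) and symmetry give $R(\phi(a))\sim R(\psi(a))$.

Conversely, suppose that the ranks agree. Let $\X$ be a countable dense subset of $\A_+$. For $b\in\X$ and rational $t>0$, apply the hypothesis to $(b-t)_+$. We obtain a partial isometry $w_{b,t}\in\M$ which implements $E_t(\phi(b))\sim E_t(\psi(b))$. Let $\B$ be the separable \Cs-algebra generated by $\phi(\A)$, $\psi(\A)$ and all the $w_{b,t}$.

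For $\eta\in\HH$, the projection onto the closed span of $\M'\B\eta$ lies in $\B'\cap\M$. It is countably decomposable, being the supremum of countably many cyclic projections. By Zorn's lemma, $I$ is the sum of an orthogonal family $\{p_j\}$ of such projections. Put $\M_j=p_j\M p_j$, $\phi_j=\phi(\cdot)p_j$ and $\psi_j=\psi(\cdot)p_j$. Each $\M_j$ is countably decomposable, and it is injective if $\M$ is.

The partial isometry $w_{b,t}p_j$ implements $E_t(\phi_j(b))\sim E_t(\psi_j(b))$ in $\M_j$. Given $a\in\A_+$ and a rational $t>0$, choose $b\in\X$ with $\|a-b\|<t$. By Lemma \ref{lsc}(1),
\[
E_{2t}(\phi_j(a))\precsim E_t(\phi_j(b))\sim E_t(\psi_j(b))\precsim R(\psi_j(a))\quad\text{in }\M_j.
\]
Lemma \ref{lsc}(2) and symmetry show that $R(\phi_j(a))\sim R(\psi_j(a))$ in $\M_j$. Theorem \ref{cgnn} gives $\phi_j\sim_w\psi_j$, and Theorem \ref{main} gives $\phi_j\sim_a\psi_j$ in $\M_j$.

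Finally, fix a finite set $\F\subseteq\A$ and $\epsilon>0$. Choose unitaries $u_j\in\M_j$ with $\|u_j^*\phi_j(a)u_j-\psi_j(a)\|\le\epsilon$ for $a\in\F$. The unitary $u=\sum_ju_j$ satisfies $\|u^*\phi(a)u-\psi(a)\|\le\epsilon$ for $a\in\F$.
\end{proof}

Thus all four conditions in Voiculescu's theorem remain equivalent for a separable nuclear \Cs-algebra in any countably decomposable semifinite von Neumann algebra.

We turn to the last application. Let $\R$ be the hyperfinite ${\rm II}_1$ factor and $\Z$ the Jiang--Su algebra. A ${\rm II}_1$ factor $\N$ is \emph{McDuff} if $\N\cong\N\mathbin{\overline\otimes}\R$. It is \emph{separably $\Z$-stable} if each of its separable \Cs-subalgebras lies in a separable \Cs-subalgebra $\B$ with $\B\cong\B\otimes\Z$. An element of $\N$ is \emph{reducible} if it commutes with a projection of $\N$ other than $0$ and $I$. Norm approximation by reducible operators was recently obtained in \cite{FJMS} for the elements of a particular \Cs-subalgebra of $\R$.

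A separable unital \Cs-algebra is \emph{approximately divisible} if, for each $m$, it admits a sequence of unital embeddings of $M_m(\CCC)\oplus M_{m+1}(\CCC)$ which is asymptotically central in norm. Toms and Winter proved that such an algebra is $\Z$-stable \cite[Theorem 2.3]{TW}.

\begin{theorem}\label{mcduff}
Let $\N$ be a McDuff ${\rm II}_1$ factor, for example $\N=\R$.
\begin{enumerate}
\item For each finite set $\F\subseteq\N$, each $k\ge2$ and each $\epsilon>0$, there is a unital embedding $\iota:M_k(\CCC)\to\N$ with $\|[\iota(b),x]\|\le\epsilon\|b\|$ for all $b\in M_k(\CCC)$ and $x\in\F$.
\item $\N$ is separably $\Z$-stable.
\item The reducible operators are norm dense in $\N$.
\end{enumerate}
\end{theorem}

\begin{proof}
(1) Write $\N=\N_0\mathbin{\overline\otimes}\R$, and realize $\R$ as the tracial infinite tensor product of copies of $M_k(\CCC)$. Let $\sigma$ be the trace-preserving endomorphism of $\N$ given by
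\[
\sigma(y\otimes b_1\otimes b_2\otimes\cdots)=y\otimes1\otimes b_1\otimes b_2\otimes\cdots.
\]
A unitary $u_n$ which cyclically permutes the first $n+1$ matrix factors satisfies $u_n^*xu_n=\sigma(x)$ for $x\in\N_0\otimes M_k(\CCC)^{\otimes n}$. The union of these subalgebras is $\|\cdot\|_2$-dense, so $\|u_n^*xu_n-\sigma(x)\|_2\to0$ for every $x\in\N$.

Apply Corollary \ref{twonorm} to the inclusion of ${\rm C}^*(\F,I)$ and to the restriction of $\sigma$. We get a unitary $u\in\N$ with $\|u^*\sigma(x)u-x\|\le\epsilon/2$ for $x\in\F$. Since $\sigma(\N)$ commutes with the first matrix factor, the embedding $\iota(b)=u^*(I\otimes b\otimes1\otimes\cdots)u$ has the required property.

(2) Let $\B_1\subseteq\N$ be a separable \Cs-subalgebra, which we may assume to contain $I$. By (1), there are separable \Cs-subalgebras $\B_1\subseteq\B_2\subseteq\cdots$ such that, for all $n$ and $k$, some sequence of unital embeddings $M_k(\CCC)\to\B_{n+1}$ asymptotically commutes with $\B_n$ in norm. Now $M_m(\CCC)\oplus M_{m+1}(\CCC)$ embeds unitally in $M_{2m+1}(\CCC)$. So the norm closure of $\bigcup_n\B_n$ is approximately divisible, and hence $\Z$-stable.

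(3) Given $x\in\N$ and $\epsilon>0$, apply (1) with $\F=\{x\}$ and $k=2$, and put $e=\iota(e_{11})$. The operator $exe+e^\perp xe^\perp$ is reducible, and its distance from $x$ is $\|[e,x]\|\le\epsilon$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Arv} William Arveson. Notes on extensions of \Cs-algebras. \emph{Duke Math. J.} \textbf{44} (1977), no. 2, 329--355.

\bibitem{Berg} I. David Berg. An extension of the Weyl--von Neumann theorem to normal operators. \emph{Trans. Amer. Math. Soc.} \textbf{160} (1971), 365--371.

\bibitem{CGNN} Alin Ciuperca, Thierry Giordano, Ping Wong Ng and Zhuang Niu. Amenability and uniqueness. \emph{Adv. Math.} \textbf{240} (2013), 325--345. Numbering as in arXiv:1207.6741.

\bibitem{Connes} Alain Connes. Classification of injective factors. \emph{Ann. of Math.} (2) \textbf{104} (1976), no. 1, 73--115.

\bibitem{Davidson} Kenneth Davidson. \emph{\Cs-algebras by example.} Fields Institute Monographs, 6. American Mathematical Society, Providence, RI, 1996.

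\bibitem{DH} Huiru Ding and Don Hadwin. Approximate equivalence in von Neumann algebras. \emph{Sci. China Ser. A} \textbf{48} (2005), no. 2, 239--247.

\bibitem{FJMS} Junsheng Fang, Chunlan Jiang, Minghui Ma and Rui Shi. A formal representation of shift structures in the hyperfinite type ${\rm II}_1$ factor. arXiv:2610.22028.

\bibitem{FKK} Hajime Futamura, Nobuhiro Kataoka and Akitaka Kishimoto. Homogeneity of the pure state space for separable \Cs-algebras. \emph{Internat. J. Math.} \textbf{12} (2001), no. 7, 813--845.

\bibitem{GN} Thierry Giordano and Ping Wong Ng. Some consequences of von Neumann algebra uniqueness. arXiv:1208.0120.

\bibitem{Hadwin1} Donald Hadwin. Nonseparable approximate equivalence. \emph{Trans. Amer. Math. Soc.} \textbf{266} (1981), no. 1, 203--231.

\bibitem{HMS} Donald Hadwin, Minghui Ma and Junhao Shen. Voiculescu's theorem in properly infinite factors. arXiv:2403.05799.

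\bibitem{HS} Donald Hadwin and Rui Shi. A note on the Voiculescu's theorem for commutative \Cs-algebras in semifinite von Neumann algebras. arXiv:1801.02510.

\bibitem{HW} Shanshan Hua and Stuart White. Uniqueness for embeddings of nuclear \Cs-algebras into type ${\rm II}_1$ factors. \emph{Adv. Math.} \textbf{499} (2026), 111032.

\bibitem{KiRo} Eberhard Kirchberg and Mikael R{\o}rdam. Central sequence \Cs-algebras and tensorial absorption of the Jiang--Su algebra. \emph{J. Reine Angew. Math.} \textbf{695} (2014), 175--214.

\bibitem{KOS} Akitaka Kishimoto, Narutaka Ozawa and Sh\^oichir\^o Sakai. Homogeneity of the pure state space of a separable \Cs-algebra. \emph{Canad. Math. Bull.} \textbf{46} (2003), no. 3, 365--372.

\bibitem{LHL} Qihui Li, Don Hadwin and Wenjing Liu. Approximate equivalence in von Neumann algebras. arXiv:2008.06619.

\bibitem{LSS} Qihui Li, Junhao Shen and Rui Shi. A generalization of the Voiculescu theorem for normal operators in semifinite von Neumann algebras. arXiv:1706.09522.

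\bibitem{Von} John von Neumann. Charakterisierung des Spektrums eines Integraloperators. \emph{Actualit\'es Sci. Indust.} \textbf{229}, Hermann, Paris, 1935.

\bibitem{Palmer} Theodore Palmer. Characterizations of \Cs-algebras. \emph{Bull. Amer. Math. Soc.} \textbf{74} (1968), 538--540.

\bibitem{STW} Christopher Schafhauser, Aaron Tikuisis and Stuart White. Nuclear \Cs-algebras: 99 problems. arXiv:2506.10902.

\bibitem{SS} Junhao Shen and Rui Shi. Approximate equivalence of representations of AH algebras into semifinite von Neumann factors. arXiv:1805.07236.

\bibitem{Takesaki3} Masamichi Takesaki. \emph{Theory of operator algebras. III.} Encyclopaedia of Mathematical Sciences, 127. Springer-Verlag, Berlin, 2003.

\bibitem{TW} Andrew Toms and Wilhelm Winter. $\Z$-stable ASH algebras. \emph{Canad. J. Math.} \textbf{60} (2008), no. 3, 703--720.

\bibitem{Voi2} Dan Voiculescu. A non-commutative Weyl--von Neumann theorem. \emph{Rev. Roumaine Math. Pures Appl.} \textbf{21} (1976), no. 1, 97--113.

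\bibitem{Voi} Dan Voiculescu. Some results on norm-ideal perturbations of Hilbert space operators. \emph{J. Operator Theory} \textbf{2} (1979), no. 1, 3--37.

\bibitem{WFS} Shilin Wen, Junsheng Fang and Rui Shi. Approximate equivalence of representations of AF algebras into semifinite von Neumann algebras. \emph{Oper. Matrices} \textbf{13} (2019), no. 3, 777--795.

\bibitem{Weyl} Hermann Weyl. \"Uber beschr\"ankte quadratische Formen, deren Differenz vollstetig ist. \emph{Rend. Circ. Mat. Palermo} \textbf{27} (1909), 373--392.

\end{thebibliography}
\end{document}
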